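\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\Ftwo}{\mathbb{F}_2}
\newcommand{\Cant}{\mathcal{C}}
\newcommand{\Acal}{\mathcal{A}}
\newcommand{\Bcal}{\mathcal{B}}
\newcommand{\vt}{\mathbin{\overline{\otimes}}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\dft}{\operatorname{def}}
\newcommand{\ip}[1]{\langle #1\rangle}

\title[A Brin--Squier theorem for von Neumann algebras]
{The von Neumann algebra of Thompson's group $F$ contains no free group factor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the $\mathrm{II}_1$ factor of Thompson's group $F$ has no subalgebra isomorphic to the free group factor $L(\Ftwo)$. Since $F$ is nonamenable, it is a finitely presented, torsion free counterexample to the von Neumann--Day problem for $\mathrm{II}_1$ factors. More generally, we show that a von Neumann algebra which embeds both in $L(F)$ and in a crossed product of an amenable tracial algebra by $\Ftwo$ must be amenable.
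\end{abstract}

\maketitle

\section{Introduction}

A group which contains the free group $\Ftwo$ cannot be amenable, and the von Neumann--Day problem asked whether this is the only obstruction to amenability. Ol'shanskii showed that it is not \cite{Olsh}, and Ol'shanskii and Sapir later gave a finitely presented counterexample \cite{OS}. Much simpler examples were found by Monod among the groups of piecewise projective homeomorphisms of the line \cite{Monod}, and Lodha and Moore isolated one of these which is finitely presented \cite{LM}. The oldest candidate of this kind is Thompson's group $F$. Brin and Squier proved in 1985 that $F$ does not contain $\Ftwo$ \cite{BS}, but its nonamenability was established only recently, by OpenAI \cite{OAI}; see also \cite{Ju,KL}.

The problem has a well known counterpart for von Neumann algebras (see \cite{Hou,Pet}). A countable group $G$ is amenable exactly when its von Neumann algebra $L(G)$ is, and amenability passes to subalgebras of $\mathrm{II}_1$ factors. One therefore asks whether a nonamenable $\mathrm{II}_1$ factor must contain $L(\Ftwo)$. The absence of free subgroups does not settle this for $L(G)$, because a subalgebra need not be generated by group elements. In fact Gaboriau and Lyons proved that $L(\mathbb Z\wr G)$ contains $L(\Ftwo)$ for every nonamenable $G$ \cite{GL}, although $\mathbb Z\wr G$ contains $\Ftwo$ only if $G$ does. Nor can the matter be decided by finitely many moments, since by a theorem of Popa the ultrapower of every $\mathrm{II}_1$ factor contains $L(\Ftwo)$ \cite{Popa}.

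We will show that the theorem of Brin and Squier nevertheless holds for von Neumann algebras.

\begin{thm}\label{main}
No von Neumann subalgebra of $L(F)$ is isomorphic to $L(\Ftwo)$.
\end{thm}

In particular $L(F)$ does not contain two freely independent Haar unitaries. By \cite{OAI}, it follows that $L(F)$ is a nonamenable $\mathrm{II}_1$ factor without $L(\Ftwo)$. The group $F$ is torsion free and has a presentation with two generators and two relations \cite{CFP}. We know of no earlier finitely presented group whose factor has these two properties. Theorem \ref{main} is a special case of the following result.

\begin{thm}\label{disjoint}
Let $\Ftwo$ act by trace preserving automorphisms on an amenable tracial von Neumann algebra $P$. A von Neumann subalgebra of $L(F)$ which is isomorphic to a von Neumann subalgebra of $P\rtimes\Ftwo$ is amenable.
\end{thm}

We will isolate a property of tracial von Neumann algebras, the \emph{product gap} (Definition \ref{gapdef}). Roughly, it says that the algebra does not come close to containing two commuting nonamenable algebras. It passes to subalgebras, and we will prove that $P\rtimes \Ftwo$ has it. Theorem \ref{disjoint} then follows from an alternative which applies to all subalgebras of $L(F)$.

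\begin{thm}\label{alternative}
Every von Neumann subalgebra of $L(F)$ either is amenable or fails to have the product gap.
\end{thm}

The plan of the proof goes back to \cite{BS}: stay away from the fixed points, and then move the support off itself to produce commutation. For a subalgebra, fixed points have to be replaced by operator valued measures, and the first step can only be taken approximately. Several other ideas are borrowed. The product gap is a quantitative relative of Ozawa's solidity \cite{Oz}, although its proof is different. Lemma \ref{walk} is a noncommutative version of an argument of Deroin, Kleptsyn, Navas and Parwani for symmetric random walks on the line \cite{DKNP}. Lemma \ref{discrete} uses the almost invariant set behind Farley's proof of the Haagerup property for $F$ \cite{Far}. Lemma \ref{riesz} is M. Riesz's theorem in a form familiar from subdiagonal algebras \cite{Ran}.

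The proofs of the three theorems do not use the nonamenability of $F$. They do use that elements of $F$ are locally prefix replacements, and we do not know whether Theorem \ref{main} holds for the groups of \cite{LM,Monod}.

Section \ref{prelim} fixes notation and lists the results which we will quote. The product gap is established for $P\rtimes\Ftwo$ in Section \ref{gap}. Section \ref{points} develops the substitute for fixed points. In Section \ref{displace} we show that a subalgebra with the product gap cannot move an approximate support off itself, and so has a fixed point inside that support. Section \ref{exhaust} repeats this until a contradiction is reached.

\section{Preliminaries}\label{prelim}

Let $\Cant$ be the space of infinite binary sequences with the lexicographic order. For a finite binary word $w$, put $\iota_w(t)=wt$ and $[w]=\iota_w(\Cant)$. We call $[w]$ a \emph{cylinder of depth} $|w|$. The group $F$ consists of the order preserving homeomorphisms $g$ of $\Cant$ such that for every sufficiently long $w$ there is a $w'$ with $g\iota_w=\iota_{w'}$. Maps act on the left.

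Let $D$ be the set of sequences which are eventually $0$. The group $F$ is transitive on $D\setminus\{0^\infty\}$, and likewise on the sequences other than $1^\infty$ which are eventually $1$ \cite{CFP}. Let $E_0$ be the set of all the maps $\iota_w$ and let $E=\{g\iota:g\in F,\ \iota\in E_0\}$. Observe that $gE_0\mathbin{\triangle}E_0$ is finite for each $g\in F$.

All von Neumann algebras will have separable predual, and a subalgebra need not contain the unit of the larger algebra. The norm of a sum $\sum x_i\otimes\overline{x_i}$ is always the minimal tensor norm. We write $M=L(F)$, with trace $\tau$, and regard $F\subseteq M\subseteq L^2(M)=\ell^2(F)$. Right multiplication by $y$ is denoted $R_y$. Besides the Powers--St\o rmer inequality $\|a^{1/2}-b^{1/2}\|_2^2\le\|a-b\|_1$, we will need the following three results.

\begin{thm}[\cite{Jol}]\label{mcduff}
$M$ is a McDuff $\mathrm{II}_1$ factor. In particular $pMp\cong M$ for every nonzero projection $p\in M$.
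\end{thm}

\begin{thm}[\cite{Con,EL,Haa}]\label{minnorm}
If $\Bcal$ is amenable and semifinite, then the operator $\xi\mapsto\sum x_i\xi x_i^*$ on $L^2(\Bcal)$ has norm at most $\|\sum x_i\otimes\overline{x_i}\|$ for all $x_1,\dots,x_n\in\Bcal$. If $N$ is tracial and not amenable, then there are a nonzero central projection $z$ and unitaries $u_1,\dots,u_n$ of $Nz$ with $\|\sum u_i\otimes\overline{u_i}\|<n$.
\end{thm}

\begin{thm}[\cite{DCH}]\label{cmap}
There is a sequence of finitely supported functions on $\Ftwo$ which converges pointwise to $1$ and consists of completely contractive multipliers. (Such a function also defines a normal complete contraction of any crossed product by $\Ftwo$.)
\end{thm}

Let $S$ be a countable $F$-set and let $\sigma$ be the permutation representation on $\ell^2(S)$. By Fell's absorption principle, $\Delta(g)=\sigma(g)\otimes g$ extends to a normal homomorphism $\Delta:M\to B(\ell^2S)\vt M$. Let $\Acal_S$ be the von Neumann algebra generated by $\Delta(M)$ and $\ell^\infty(S)$. This is the crossed product $\ell^\infty(S)\rtimes F$, and we give it the trace associated with counting measure. If $x\in\Acal_S$, then the matrix entry $x_{s's}\in M$ is supported on $\{g:gs=s'\}$. The map $1_s\Delta(g)\mapsto\delta_s\otimes g$ identifies $L^2(\Acal_S)$ with $\ell^2(S)\otimes L^2(M)$. Left multiplication becomes the given action of $\Acal_S$, and right multiplication by $\Delta(y)$ becomes $1\otimes R_y$.

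\begin{defn}
An \emph{$S$-column} is a family $\eta=(\eta_s)_{s\in S}$ in $M$ with $\sum_s\eta_s^*\eta_s=1$. It is \emph{balanced} if the map $V_\eta:x\mapsto\Delta(x)\eta$ extends to an isometry from $L^2(M)$ to $\ell^2(S)\otimes L^2(M)$. When a finite set $\Sigma$ of unitaries of $M$ has been fixed, the \emph{defect} of $\eta$ is
\[
\dft(\eta)=\max_{\gamma\in\Sigma}\|\Delta(\gamma)\eta-\eta\gamma\|_2 .
\]
\end{defn}

We will regard a column both as a unit vector in $\ell^2(S)\otimes L^2(M)$ and as a matrix over $M$.

\begin{lem}\label{compose}
If $\eta$ is a balanced $S$-column and $\theta$ is a balanced $S'$-column, then $\eta*\theta=(V_\theta\eta_s)_{s\in S}$ is a balanced $(S\times S')$-column. It satisfies $\dft(\eta*\theta)\le\dft(\eta)+\dft(\theta)$ and $\sum_{s'}\|(\eta*\theta)_{s,s'}\|_2^2=\|\eta_s\|_2^2$.
\end{lem}

\begin{proof}
We have $\sum_s\theta^*\Delta(\eta_s^*\eta_s)\theta=1$, so $\eta*\theta$ is a column. The isometry $1\otimes V_\theta$ carries $\eta$ to $\eta*\theta$ and intertwines the two actions of $M$ given by $\Delta$. This shows that $\eta*\theta$ is balanced and gives the last assertion. Finally
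\[
\Delta(\gamma)(\eta*\theta)-(\eta*\theta)\gamma=(1\otimes V_\theta)(\Delta(\gamma)\eta-\eta\gamma)+\big(\Delta(\eta_s)(\Delta(\gamma)\theta-\theta\gamma)\big)_{s},
\]
and the two terms have norms at most $\dft(\eta)$ and $\dft(\theta)$.
\end{proof}

\section{The product gap}\label{gap}

In this section we will define the product gap and verify it for crossed products by $\Ftwo$. Thompson's group plays no role here.

Let $\Lambda$ be a group with a finitely supported symmetric probability measure $m$, and write $m_n$ for the $n$th convolution power of $m$. A \emph{commuting pair} in a semifinite von Neumann algebra $\Bcal$ is a homomorphism $\pi$ from $\Lambda\times\Lambda$ to the unitary group of a corner of $\Bcal$. Its restrictions to the two factors are denoted $\pi_1$ and $\pi_2$, and its \emph{radius} is
\[
\max_{i=1,2}\Big\|\sum_\gamma m(\gamma)\,\pi_i(\gamma)\otimes\overline{\pi_i(\gamma)}\Big\|.
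\]
Two commuting pairs $\pi$ and $\pi'$ determine commuting self-adjoint contractions
\[
\Phi_i(\xi)=\sum_\gamma m(\gamma)\,\pi_i(\gamma)\,\xi\,\pi'_i(\gamma)^*\qquad(i=1,2)
\]
of $L^2(\Bcal)$.

\begin{defn}\label{gapdef}
A tracial von Neumann algebra $N$ has the \emph{product gap} if for every $\rho<1$ there is a $\kappa\in(0,1)$ such that $\|\Phi_1\Phi_2\|\le\kappa^2$ for all $(\Lambda,m)$ and all commuting pairs $\pi,\pi'$ in $N\vt B(\ell^2)$ of radius at most $\rho$.
\end{defn}

The inequality implies that the spectral subspaces of $\Phi_1$ and $\Phi_2$ for the interval $(\kappa,1]$ are orthogonal. The property does not depend on the choice of trace. It passes to subalgebras, since the $L^2$-space of a subalgebra is a sub-bimodule.

For the rest of this section, $\Gamma=\Ftwo$ acts on an amenable tracial algebra $(P,\tau)$ by trace preserving automorphisms $\alpha_g$, and $Q=P\rtimes\Gamma$. If $z\in Q$ has Fourier coefficients $\hat z(g)\in P$, put $z(x,y)=\alpha_x(\hat z(x^{-1}y))$. These are the matrix entries of the usual embedding of $Q$ in $B(\ell^2\Gamma)\vt P$. We identify $\Gamma$ with the vertex set of its Cayley tree and write $[x,y]$ for a geodesic.

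Fix $q\in(0,1)$, and retain each edge of the tree independently with probability $q$. Let $\mathcal T$ be the space of nonempty subtrees, and let $\nu(A)$ be the expected number of clusters which belong to $A\subseteq\mathcal T$. This is a $\sigma$-finite $\Gamma$-invariant measure. Hence
\[
Q_q=(L^\infty(\mathcal T,\nu)\vt P)\rtimes\Gamma
\]
is semifinite and contains $Q$. Let $p\in Q_q$ be the indicator of the set of subtrees containing $1$, so that $\Tr(p)=1$. The set of subtrees containing $x_1,\dots,x_k$ has measure $q^{\ell(x)}$, where $\ell(x)$ is the number of edges in the tree which these points span.

\begin{lem}\label{fourpoint}
There is a constant $C_q$ with the following property. Let $(z_a)$ and $(y_b)$ be finite families of contractions in $Q$, and let $(s_a)$ and $(t_b)$ be probability vectors. If $\|\sum s_az_a\otimes\overline{z_a}\|\le r$ and $\|\sum t_by_b\otimes\overline{y_b}\|\le r$, then
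\[
\Big|\sum_{a,b}s_at_b\Tr(pz_a\,py_b\,pz_a^*\,py_b^*)\Big|\le C_qr .
\]
\end{lem}

\begin{proof}
By Theorem \ref{cmap} we may assume that the $z_a$ and $y_b$ are finitely supported. Then $\Tr(pz\,py\,pz^*\,py^*)$ is the sum of
\[
q^{\ell(x)}\,\tau\big(z(x_1,x_2)\,y(x_2,x_3)\,z^*(x_3,x_4)\,y^*(x_4,x_1)\big)
\]
over the quadruples $x\in\Gamma^4$, taken modulo left translation.

Put $A=[x_1,x_2]\cap[x_3,x_4]$ and $B=[x_2,x_3]\cap[x_4,x_1]$. If $A$ is empty, then an edge separating $[x_1,x_2]$ from $[x_3,x_4]$ lies in $B$. If $A$ and $B$ are both nonempty, then the four geodesics meet pairwise, and so $A\cap B$ is nonempty. A nonempty finite tree has one more vertex than it has edges. Therefore
\[
1=\sum_c\pm\big(1_A(c)+1_B(c)-1_{A\cap B}(c)\big),
\]
where $c$ ranges over the vertices (with sign $+$) and the edges (with sign $-$).

Insert this identity in the sum and translate $c$, rather than $x$, to a standard position. As $\Gamma$ acts freely, with one orbit of vertices and two of edges, we are left with nine sums over all $x\in\Gamma^4$. In each of them $c$ is fixed and contains the vertex $1$. This vertex lies in the tree spanned by $x$, so $q^{\ell(x)}$ is the probability that all the $x_i$ belong to the cluster $C$ of $1$.

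Consider a sum which comes from $1_A(c)$. Let $Y_b$ be the compression of the matrix of $y_b$ to $\ell^2(C)$. Let $Z_a$ be the compression of the matrix of $z_a$, with the entries for which $c\not\subseteq[x,y]$ replaced by $0$. The sum is
\[
\mathbb E\sum_{a}s_a\Big\langle\sum_bt_bY_b^*Z_aY_b,\;Z_a\Big\rangle ,
\]
the inner product being that of $L^2(B(\ell^2\Gamma)\vt P)$. By Theorem \ref{minnorm}, its modulus is at most $r\max_a\mathbb E\|Z_a\|_2^2$. For each $g$ there are at most $|g|+1$ pairs $(x,y)$ with $x^{-1}y=g$ and $c\subseteq[x,y]$. Thus
\[
\mathbb E\|Z_a\|_2^2\le\sum_g(|g|+1)q^{|g|}\|\hat z_a(g)\|_2^2\le\sup_n\,(n+1)q^n .
\]
The sums which come from $1_B(c)$ are estimated in the same way, with the roles of $z$ and $y$ exchanged. In those which come from $1_{A\cap B}(c)$, the entries of $Y_b$ with $c\not\subseteq[x,y]$ must also be replaced by $0$. This operation subtracts from a matrix its block diagonal part with respect to the components of the complement of $c$. It has completely bounded norm at most $2$, and so it costs a factor of at most $4$.
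\end{proof}

\begin{prop}\label{crossed}
$Q=P\rtimes\Ftwo$ has the product gap, with $\kappa=\rho^{1/6}$ for $0<\rho<1$.
\end{prop}

\begin{proof}
Let $\pi$ be a commuting pair in $Q\vt B(\ell^2)$ of radius at most $\rho$, and write $x_{11}\in Q$ for the upper left entry of $x\in Q\vt B(\ell^2)$. We will first prove that
\begin{equation}\label{decay}
\sum_{a,b\in\Lambda}m_{2n}(a)\,m_{2n}(b)\,\|\pi(a,b)_{11}\|_2^2\le\rho^{2n/3}\qquad(n\ge1).
\end{equation}

Work in $Q_q\vt B(\ell^2)$. Let $\Psi=\Phi_1\Phi_2$, formed with $\pi'=\pi$, and put $\tilde p=p\otimes e_{11}$ and $p_{ab}=\pi(a,b)\tilde p\,\pi(a,b)^*$. The element
\[
T=\Psi^n(\tilde p)=\sum_{a,b}m_n(a)m_n(b)\,p_{ab}
\]
is positive and has trace at most $1$. It is the compression, by the unit vector $(m_n(a)^{1/2})_a$, of the matrix $G$ with entries $(m_n(a)m_n(b))^{1/2}p_{ab}$. Therefore
\[
\|T\|_4^4\le\Tr(GG^*GG^*)=\sum m_n(a)m_n(a')m_n(b)m_n(b')\Tr(p_{ab}\,p_{a'b}\,p_{a'b'}\,p_{ab'}).
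\]
Because $\pi_1$ and $\pi_2$ commute, the last trace equals $\Tr(pz\,py\,pz^*\,py^*)$ with $z=\pi_1(a^{-1}a')_{11}$ and $y=\pi_2(b^{-1}b')_{11}$. The elements $a^{-1}a'$ and $b^{-1}b'$ are independent with law $m_{2n}$. So Lemma \ref{fourpoint} applies with $r=\rho^{2n}$, and H\"older's inequality gives
\[
\|\Psi^n(\tilde p)\|_2^2\le\|T\|_1^{2/3}\|T\|_4^{4/3}\le(C_q\rho^{2n})^{1/3}.
\]
Since this holds for all $n$ and $\Psi$ is self-adjoint, the spectral measure of the unit vector $\tilde p$ is carried by $[-\rho^{1/3},\rho^{1/3}]$. Consequently $\|\Psi^n(\tilde p)\|_2^2\le\rho^{2n/3}$, a bound which no longer involves $q$. Now $\|\Psi^n(\tilde p)\|_2^2$ is the left side of (\ref{decay}) with each $\|z\|_2^2$ replaced by $\sum_gq^{|g|}\|\hat z(g)\|_2^2$. Letting $q\to1$ proves (\ref{decay}).

Next let $\pi$ and $\pi'$ both have radius at most $\rho$. Let $x$ and $y$ be unitaries of $Q\vt B(\ell^2)$ and let $\xi=x(1\otimes e_{11})y^*$. Then
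\[
\|(\Phi_1\Phi_2)^n\xi\|_2^2=\sum_{a,b}m_{2n}(a)m_{2n}(b)\big\langle(x^*\pi(a,b)x)_{11},\,(y^*\pi'(a,b)y)_{11}\big\rangle .
\]
By the Cauchy--Schwarz inequality and (\ref{decay}), applied to $x^*\pi x$ and $y^*\pi'y$, this is at most $\rho^{2n/3}$. Thus $\xi$ lies in the spectral subspace of $\Phi_1\Phi_2$ for $[-\rho^{1/3},\rho^{1/3}]$. Such vectors span a dense subspace.
\end{proof}

\section{Invariant points}\label{points}

In this section we will introduce the objects which stand in for the fixed points of a subgroup of $F$, and show how to produce them and how to approximate them. From now on $\Lambda$ is a group of unitaries of $M$, generated by the finite support $\Sigma$ of a symmetric probability measure $m$, and $N$ is the von Neumann algebra generated by $\Lambda$. Defects are computed with respect to $\Sigma$.

\begin{defn}
An \emph{observable} is a unital positive linear map $\mu:C(\Cant)\to B(L^2(M))$ such that $g\mu(f)g^{-1}=\mu(f\circ g^{-1})$ for all $g\in F$. It is \emph{$N$-invariant} if its values commute with $R_y$ for every $y\in N$.
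\end{defn}

We also view an observable as a positive operator valued measure, writing $\mu(K)$ for $\mu(1_K)$. The basic example is attached to a point $a\in\Cant$, and is given by $P_a(f)h=f(h(a))h$ for $h\in F$. It is $L(H)$-invariant if the subgroup $H$ fixes $a$. More generally, call a countable family $y=(y_r)$ in $M$ a \emph{row} if $\sum y_ry_r^*=1$. Each row gives an observable
\[
\mu_{a,y}(f)=\sum_rR_{y_r}^*P_a(f)R_{y_r},
\]
and $\mu_{a,\gamma y}=R_\gamma^*\mu_{a,y}R_\gamma$ for $\gamma\in\Lambda$. Put $\omega_n=\frac1n\sum_{k=1}^nm_k$. This measure is symmetric and satisfies $\|m*\omega_n-\omega_n\|_1\le2/n$.

\begin{lem}\label{walk}
Let $a\in\Cant$ and let $y$ be a row. Every pointwise weak limit of a subsequence of $\mu_n=\sum_\gamma\omega_n(\gamma)\mu_{a,\gamma y}$ is an $N$-invariant observable.
\end{lem}

\begin{proof}
Let $\Pi_\ge$ and $\Pi_>$ be the projections of $\ell^2(F)$ onto the spans of $\{k:k(a)\ge a\}$ and $\{k:k(a)>a\}$. We apply them entrywise to matrices. For rows $x$ and $z$, and for $\Pi$ either of these projections, put
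\[
B_\Pi(x,z)=z\,\Pi(z^*x).
\]
This is a row of elements of $L^2(M)$, indexed in the same way as $x$. Its $2$-norm is at most $\|z^*x\|_2=1$, and $B_\Pi(\beta x,\beta z)=\beta B_\Pi(x,z)$ for $\beta\in\Lambda$.

Let $K$ be a clopen initial segment of $\Cant$, and abbreviate $P_a(K)$ to $P_K$. Then $\mu_{a,z}(K)1=(P_Kz)z^*$, and we claim that
\begin{equation}\label{split}
\ip{\mu_{a,z}(K)1,\mu_{a,x}(K)1}=\ip{B_{\Pi_\ge}(x,z),P_Kx}+\ip{P_Kz,B_{\Pi_>}(z,x)}.
\end{equation}
Both sides are $\|\cdot\|_2$-continuous on norm bounded sets of families $x,z$, normalized or not. By Kaplansky's density theorem it is enough to check (\ref{split}) for finite families of finitely supported elements. The left side is then $\ip{(P_Kz)(z^*x),P_Kx}$. This is a sum over pairs $(h,k)$, where $h$ comes from $z$ and $k$ comes from $z^*x$, subject to the conditions $h(a)\in K$ and $hk(a)\in K$. If $k(a)\ge a$, then the first condition follows from the second, and these pairs give the first term on the right. If $k(a)<a$, then the second condition follows from the first, and these pairs give the second term. Expanding the square by means of (\ref{split}), we obtain
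\begin{equation}\label{square}
\begin{split}
&\|\mu_{a,z}(K)1-\mu_{a,x}(K)1\|_2^2\\
&\qquad\le\sum_\Pi\big(\|B_\Pi(x,x)-B_\Pi(x,z)\|_2+\|B_\Pi(z,z)-B_\Pi(z,x)\|_2\big).
\end{split}
\end{equation}

Now write $\omega=\omega_n$ and let $x$ be the row $(\omega(\gamma)^{1/2}\gamma y)_{\gamma}$, so that $\mu_n=\mu_{a,x}$. For a finitely supported probability measure $\omega'$ on $\Lambda$, put
\[
b(\gamma,\omega')=\sum_{\gamma'}\omega'(\gamma')B_\Pi(\gamma y,\gamma'y).
\]
Then $B_\Pi(x,\beta x)=(\omega(\gamma)^{1/2}b(\gamma,\beta\omega))_\gamma$ and $\|b(\gamma,\beta\omega)\|_2=\|b(\beta^{-1}\gamma,\omega)\|_2\le1$. Since $m$ is symmetric,
\begin{align*}
&\sum_\beta m(\beta)\|B_\Pi(x,\beta x)-B_\Pi(x,x)\|_2^2\\
&\qquad=\sum_\gamma(m*\omega+\omega)(\gamma)\|b(\gamma,\omega)\|_2^2-2\operatorname{Re}\sum_\gamma\omega(\gamma)\ip{b(\gamma,m*\omega),b(\gamma,\omega)} .
\end{align*}
This would vanish if $m*\omega$ were replaced by $\omega$, and so it is at most $6/n$.

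Apply (\ref{square}) with $z=\beta x$, where $\beta\in\Sigma$. Note that $\|B_\Pi(z,z)-B_\Pi(z,x)\|_2=\|B_\Pi(x,x)-B_\Pi(x,\beta^{-1}x)\|_2$. We conclude that
\[
\|(R_\beta^*\mu_n(K)R_\beta-\mu_n(K))1\|_2\to0 .
\]
The clopen initial segments are permuted by $F$, so by covariance the same holds with any $h\in F$ in place of the vector $1$. Their indicators span a dense subspace of $C(\Cant)$. Hence the values of a limit commute with every $R_\beta$.
\end{proof}

A balanced $D$-column $\theta$ also determines an observable, namely $\mu_\theta(f)=V_\theta^*(f|_D\otimes1)V_\theta$.

\begin{lem}\label{discrete}
If $\mu$ is an $N$-invariant observable, then there are balanced $D$-columns $\theta_j$ such that $\dft(\theta_j)\to0$ and $\mu_{\theta_j}(f)\to\mu(f)$ weakly for every $f\in C(\Cant)$.
\end{lem}

\begin{proof}
Fix $\varepsilon\in(0,1)$. Let $\mathcal Y$ be the set of those $Y\subseteq E$ for which $Y\setminus E_0$ is finite. Give it the product of the Bernoulli measure of parameter $\varepsilon$ on the subsets of $E_0$ and the counting measure on the finite subsets of $E\setminus E_0$. The group $F$ preserves the class of this measure. Let $U$ be the Koopman representation, and let $\chi\in L^2(\mathcal Y)$ be the indicator of $\{Y:Y\subseteq E_0\}$. Then
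\[
\ip{U_g\chi,\chi}=(1-\varepsilon)^{|gE_0\triangle E_0|/2},
\]
so that $\|U_g\chi-\chi\|\to0$ as $\varepsilon\to0$ for each $g$.

Say that $\iota\in Y$ is \emph{maximal} if every other member of $Y$ whose image meets $\iota(\Cant)$ has its image properly contained in $\iota(\Cant)$. Distinct maximal members have disjoint images. On $L^2(\mathcal Y)\otimes L^2(M)$ define
\[
Q_\iota=1_{\{Y\,:\,\iota\text{ is a maximal member of }Y\}}\otimes\mu(\iota(\Cant))\qquad(\iota\in E).
\]
These positive operators commute with the right action of $N$, they are permuted by conjugation by $U_g\otimes g$, and their sum is at most $1$. For a random $Y\subseteq E_0$, any given point almost surely lies in the image of a member of $Y$, and hence in that of a maximal one. So $\sum Q_\iota$ fixes $\chi\otimes x$ for every $x$. By covariance it also fixes $U_g\chi\otimes x$. The contraction
\[
W\xi=\sum_\iota\delta_\iota\otimes Q_\iota^{1/2}\xi\ \in\ \ell^2(E)\otimes L^2(\mathcal Y)\otimes L^2(M)
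\]
is therefore isometric on the span of these vectors. It intertwines the diagonal actions of $F$ and the right actions of $N$.

Let $f\in\ell^\infty(D)$ act on the target of $W$ as multiplication by $f(\iota(0^\infty))$. Together with the action of $F$, this is a regular covariant representation. It thus extends to a normal representation of $\Acal_D$, which commutes with the right action of $N$. Let $\psi$ be the state of $\Acal_D$ given by $v=W(\chi\otimes1)$. Then $\psi\circ\Delta=\tau$. Moreover, for $\gamma\in\Sigma$ with Fourier coefficients $\hat\gamma(g)$,
\[
\|\Delta(\gamma)v-v\gamma\|^2\le\sum_g|\hat\gamma(g)|^2\|U_g\chi-\chi\|^2\to0\qquad(\varepsilon\to0).
\]
It follows that the density $T\in L^1(\Acal_D)$ of $\psi$ satisfies $\|\Delta(\gamma)T\Delta(\gamma)^*-T\|_1\to0$. Put $\theta=T^{1/2}\in\ell^2(D)\otimes L^2(M)$. Since $\psi\circ\Delta=\tau$, we have $\|\Delta(x)\theta\|_2=\|\theta x\|_2=\|x\|_2$ for all $x\in M$. This says that $\theta$ is a balanced column. Its defect tends to $0$ by the Powers--St\o rmer inequality.

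Finally, for $g,h\in F$ and $f\in C(\Cant)$,
\[
\ip{\mu_\theta(f)g,h}=\sum_\iota f(\iota(0^\infty))\ip{Q_\iota(U_g\chi\otimes g),U_h\chi\otimes h}=\ip{\mu(f_\varepsilon)g,h}+o(1).
\]
Here $f_\varepsilon(t)=\sum_{k\ge0}\varepsilon(1-\varepsilon)^kf((t{\restriction}k)0^\infty)$, and $f_\varepsilon$ converges uniformly to $f$.
\end{proof}

\section{Displacement}\label{displace}

In this section and the next we assume in addition that $N$ has the product gap and that
\[
\rho=\Big\|\sum_\gamma m(\gamma)\,\gamma\otimes\overline\gamma\Big\|<1 .
\]
Let $\kappa$ be as in Definition \ref{gapdef} and put $\delta_0=(1-\kappa)/16$. Let $e$ be the projection of $L^2(M)$ onto $L^2(N)$, and let $\Bcal=\ip{M,e}$ be the commutant of the right action of $N$. This algebra is a corner of $N\vt B(\ell^2)$, and its trace satisfies $\Tr(xey)=\tau(xy)$.

A \emph{framed} $F$-set is a countable $F$-set $S$ together with clopen sets $K_s\subseteq\Cant$ such that every element of the stabilizer $F_s$ is the identity outside $K_s$. Our goal is the following proposition.

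\begin{prop}\label{inside}
For each $d$ there is a $c(d)>0$ with the following property. Let $S$ be a framed $F$-set, let $\eta$ be an $S$-column, and let $\pi:N\to\Acal_S$ be a unital $*$-homomorphism. Suppose that
\begin{enumerate}
\item $\|\pi(\gamma)\eta-\eta\gamma\|_2\le\delta_0$ for all $\gamma\in\Sigma$;
\item $K_s$ is a union of cylinders of depth $d$ whenever $\eta_s\ne0$.
\end{enumerate}
Then there is an $N$-invariant observable $\mu$ such that $\sum_s\ip{\mu(K_s)\eta_s,\eta_s}\ge c(d)$.
\end{prop}

It will be important that $c(d)$ does not depend on $S$, $\eta$ or $\pi$. Given $S$ and $\pi$, consider the self-adjoint contraction
\[
\Phi(\xi)=\sum_\gamma m(\gamma)\,\pi(\gamma)\,\xi\,\pi(\gamma)^*
\]
of $L^2(B(\ell^2S)\vt\Bcal)$. The vectors of this space are matrices with entries $\xi_{st}\in L^2(\Bcal)$. The product gap enters only through the next lemma.

\begin{lem}\label{orthogonal}
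Let $\xi$ belong to the spectral subspace of $\Phi$ for $(\kappa,1]$. If $h,k\in F$ satisfy $hK_s\cap K_{s'}=\emptyset$ and $kK_t\cap K_{t'}=\emptyset$, then $\ip{h\xi_{st}k^{-1},\xi_{s't'}}=0$.
\end{lem}

\begin{proof}
For each $r$ in the orbit $O_s$ of $s$, choose $g_r\in F$ with $g_rs=r$, taking $g_s=1$. Let $U_{s,h}$ be the diagonal matrix whose entries are $hg_r^{-1}$ for $r\in O_s$ and $0$ elsewhere. Its support $1_{O_s}$ is central in $\Acal_S$. Thus $\pi^{s,h}(\gamma)=U_{s,h}\pi(\gamma)U_{s,h}^*$ is a representation of $\Lambda$ in a corner of $B(\ell^2S)\vt M$. Its matrix entries lie in $L(hF_sh^{-1})$, and the elements of $hF_sh^{-1}$ are the identity outside $hK_s$. The first disjointness assumption therefore implies that the entries of $\pi^{s,h}$ commute with those of $\pi^{s',1}$.

In $B(\ell^2S)\vt B(\ell^2S)\vt\Bcal$, let $\pi^{s,h}$ use the first matrix factor, with $1_{O_{s'}}$ in the second. Let $\pi^{s',1}$ use the second factor, with $1_{O_s}$ in the first. This gives a commuting pair, and its radius is at most $\rho$ because $*$-homomorphisms do not increase minimal tensor norms. In the same way, $\pi^{t,k}$ and $\pi^{t',1}$ give a second commuting pair. Let $\Phi_1$ and $\Phi_2$ be the associated operators.

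Put $\xi^1=U_{s,h}\xi U_{t,k}^*$ and $\xi^2=U_{s',1}\xi U_{t',1}^*$. The vectors $\xi^1\otimes e_{s't'}$ and $e_{st}\otimes\xi^2$ lie in the spectral subspaces for $(\kappa,1]$ of $\Phi_1$ and $\Phi_2$ respectively, so they are orthogonal. Their inner product is $\ip{\xi^1_{st},\xi^2_{s't'}}=\ip{h\xi_{st}k^{-1},\xi_{s't'}}$.
\end{proof}

In what follows, $p$-norms of matrices over $M$ are taken with respect to $\operatorname{tr}\otimes\tau$.

\begin{lem}\label{riesz}
There is an absolute constant $C$ with the following property. Let $I$ and $J$ be cylinders and let $p\ge2$ be an even integer. The map on finite matrices over $\mathbb C[F]$ which retains only the terms $h$ with $hI\cap J=\emptyset$ has norm at most $Cp$ for $\|\cdot\|_p$.
\end{lem}

\begin{proof}
Fix $a\in\Cant$. Retaining the terms with $h(a)=a$ is a conditional expectation, hence a contraction. Suppose that $X$ is self-adjoint and has no such terms. The part of $X$ with $h(a)>a$ has the form $(X+iY)/2$ with $Y$ self-adjoint. These elements $h$ form a semigroup which omits $1$, so $(X+iY)^p$ has trace $0$. Expanding and using H\"older's inequality, we get $2\|Y\|_p^p\le(\|X\|_p+\|Y\|_p)^p$, and so $\|Y\|_p\le2p\|X\|_p$. It follows that the projections onto $\{h:h(a)\le a\}$ and $\{h:h(a)\ge a\}$ have norm $O(p)$.

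The set of $h$ with $hI\cap J=\emptyset$ is the disjoint union of $\{h:hI<J\}$ and $\{h:hI>J\}$. If the first set is nonempty, then there is a $k\in F$ taking $a=\max I$ to the immediate predecessor of $\min J$. The set is then the translate $k\{h:h(a)\le a\}$. The second set is handled symmetrically.
\end{proof}

\begin{proof}[Proof of Proposition \ref{inside}]
Let $\zeta=\eta e\eta^*$, a projection of trace $1$ in $B(\ell^2S)\vt\Bcal$. Since $e$ commutes with $N$, hypothesis (1) gives $\|\Phi\zeta-\zeta\|_2\le2\delta_0$. Fix, once and for all, a smooth function $\varphi:[-1,1]\to[0,1]$ which is $0$ on $[-1,\kappa]$ and $1$ on $[(1+\kappa)/2,1]$. The vector $\xi=\varphi(\Phi)\zeta$ is self-adjoint, lies in the spectral subspace for $(\kappa,1]$, and satisfies
\[
\|\xi\|_2\le1,\qquad\|\xi-\zeta\|_2\le\frac{4\delta_0}{1-\kappa}=\frac14 .
\]
For $\gamma\in\Lambda$ let $X(\gamma)=\eta\gamma\eta^*\in B(\ell^2S)\vt M$. Its operator norm and its $2$-norm are both $1$, and $X(\gamma)\zeta X(\gamma)^*=\zeta$. Hence
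\begin{equation}\label{overlap}
|\ip{X(\gamma)\xi,\xi X(\gamma)}|\ge\tfrac12\qquad\text{for all }\gamma\in\Lambda .
\end{equation}

For a matrix $X$ of finite $2$-norm, let $X^\flat$ be obtained by retaining, in each entry $X_{s's}$, only the terms $h$ with $hK_s\cap K_{s'}\ne\emptyset$. Let $X^\sharp=X-X^\flat$. The main step is to show that
\begin{equation}\label{bad}
\|X(\gamma)^\flat\|_2\ge c_1\qquad\text{for all }\gamma\in\Lambda,
\end{equation}
where $c_1>0$ depends only on $d$ and $\varphi$.

Let $X$ be a finite matrix over $\mathbb C[F]$, indexed by points $s$ with $\eta_s\ne0$, such that $\|X\|\le1$ and $\|X\|_2\le1$. By Lemma \ref{orthogonal},
\[
\ip{X^\sharp\xi,\xi X^\sharp}=\sum_{s,s',t,t'}\ip{X^\sharp_{s's}\,\xi_{st}\,(X^\sharp_{t't})^*,\,\xi_{s't'}}=0 .
\]
If $\beta$ is the larger of $\|X^\flat\xi\|_2$ and $\|(X^\flat)^*\xi\|_2$, it follows that
\begin{equation}\label{beta}
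|\ip{X\xi,\xi X}|\le2\beta+\beta^2 .
\end{equation}
We have no bound on the operator norm of $X^\flat$, and so we will estimate $\beta$ using $p$-norms. By hypothesis (2), $X^\sharp$ is obtained from $X$ by $4^d$ successive operations, one for each pair $(I,J)$ of cylinders of depth $d$. The operation for $(I,J)$ applies the map of Lemma \ref{riesz} to the rectangular block $\{(s',s):J\subseteq K_{s'},\ I\subseteq K_s\}$ and leaves the other entries alone. As $\|X\|_p\le1$, there is an absolute constant $C'$ such that
\[
\|X^\flat\|_p\le(C'p)^{4^d}\qquad\text{for all even }p\ge2 .
\]

Expand $\varphi=\sum_ja_jT_j$ in Chebyshev polynomials. Since $\varphi$ is smooth, the $a_j$ decay faster than any power of $j$. Put $\zeta_j=T_j(\Phi)\zeta$. For every $Z\in B(\ell^2S)\vt M$ we have
\[
\|Z\zeta_j\|_2\le\|Z\|\qquad\text{and}\qquad\|Z\zeta_j\|_2\le3^j\|Z\|_2 .
\]
The first inequality holds because $\|\zeta_j\|_2\le1$. For the second, the absolute values of the coefficients of $T_j$ sum to at most $3^j$, and $\|Z\pi(\gamma)\zeta\pi(\gamma)^*\|_2=\|Z\pi(\gamma)\eta\|_2\le\|Z\|_2$ for all $\gamma\in\Lambda$.

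Let $Y$ be $X^\flat$ or its adjoint, and let $p=2j+2$. Write $Y=Y'+Y''$, where $Y'$ is $Y$ times the spectral projection of $|Y|$ for $[0,3\|Y\|_p]$. Then $\|Y'\|\le3\|Y\|_p$ and $\|Y''\|_2\le3^{-j}\|Y\|_p$, so that $\|Y\zeta_j\|_2\le4\|Y\|_p$. Altogether,
\[
\beta\le\sum_j|a_j|\min\Big\{3^j\|X^\flat\|_2,\ 4\big(C'(2j+2)\big)^{4^d}\Big\}.
\]
By dominated convergence there is a $c_1>0$, depending only on $d$ and $\varphi$, such that $\|X^\flat\|_2<c_1$ implies $\beta\le1/10$. By Kaplansky's density theorem, $X(\gamma)$ is a limit of matrices $X$ of the kind considered, both in $2$-norm and $*$-strongly. Comparing (\ref{beta}) with (\ref{overlap}) now proves (\ref{bad}).

It remains to extract the observable. Let $y$ be the row $(\eta_s^*)_{s}$. For $a\in\Cant$ put
\[
b_a(\gamma)=\sum_{s'}\ip{\mu_{a,\gamma y}(K_{s'})\eta_{s'},\eta_{s'}}=\sum_{s,s'}\|P_a(K_{s'})X(\gamma)_{s's}\|_2^2 .
\]
Let $A=\{w0^\infty:|w|=d\}$. If two intervals of $\Cant$ meet, then one of them contains the minimum of the other. So if $\eta_s$ and $\eta_{s'}$ are nonzero and $hK_s$ meets $K_{s'}$, there is an $a\in A$ with $h(a)\in K_{s'}$ or $h^{-1}(a)\in K_s$. Since $X(\gamma)^*=X(\gamma^{-1})$, inequality (\ref{bad}) yields
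\[
c_1^2\le\sum_{a\in A}\big(b_a(\gamma)+b_a(\gamma^{-1})\big).
\]
Average this with respect to the symmetric measures $\omega_n$. For some $a\in A$ and infinitely many $n$, we get $\sum_\gamma\omega_n(\gamma)b_a(\gamma)\ge2^{-d-1}c_1^2$. Pass to a subsequence of these $n$ along which the observables of Lemma \ref{walk} converge. The limit is as required, with $c(d)=2^{-d-1}c_1^2$.
\end{proof}

\section{Exhaustion}\label{exhaust}

In this section we will show that the assumptions made in Section \ref{displace} are contradictory. The strategy is to adjoin almost invariant points one at a time, always trying to land in a cylinder which is not yet occupied. The total progress is bounded. On the other hand, the complement of the points already chosen is an approximate support for $N$, and Proposition \ref{inside} will supply a further point which makes a definite amount of progress.

Put $\delta=(\delta_0/7)^2$. Say that $r\in D^n$ \emph{occupies} a cylinder if one of its coordinates lies in that cylinder. For a $D^n$-column $\eta$ and a word $w$, let
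\[
p_\eta(w)=\sum_{r\text{ occupies }[w]}\|\eta_r\|_2^2\qquad\text{and}\qquad I(\eta)=\sum_w4^{-|w|}p_\eta(w)\le2 .
\]
By Lemma \ref{compose}, $p_{\eta*\theta}(w)\ge p_\eta(w)$ whenever $\eta$ and $\theta$ are balanced.

We define balanced $D^n$-columns $\eta^n$ recursively, starting with the trivial column $\eta^0=1$. Given $\eta^n$, let $G_n$ be the supremum of $I(\eta^n*\theta)-I(\eta^n)$ over the balanced $D$-columns $\theta$ of defect at most $2^{-n-1}\delta$. There is at least one such column, namely $\delta_{0^\infty}\otimes1$. Choose a $\theta$ which attains at least $G_n/2$ and set $\eta^{n+1}=\eta^n*\theta$. Then $\dft(\eta^n)\le\delta$ for all $n$, and
\begin{equation}\label{gains}
\sum_nG_n\le4 .
\end{equation}

\begin{lem}\label{frames}
There are $d$ and $k$ such that for every $n\ge k$ there is an $N$-invariant observable $\mu$ with
\[
\sum_{r\in D^n}\ip{\mu(U_r)\eta^n_r,\eta^n_r}\ge c(d).
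\]
Here $U_r$ is the union of the cylinders of depth $d$ which $r$ does not occupy.
\end{lem}

\begin{proof}
We begin by choosing the constants. For $\gamma\in\Sigma$, choose $\gamma^0\in\mathbb C[F]$ with $\|\gamma^0\|\le1$ and $\|\gamma^0-\gamma\|_2\le\delta$. Let $A\subseteq F$ be the union of the supports of the $\gamma^0$, and let $B\ge1$ bound their $\ell^1$-norms. Choose $d_0$ so that whenever $g\in A$ and $|w|=d_0$, we have $g\iota_w=\iota_{w'}$ for some $w'$ with $|w'|\le2d_0$.

The numbers $p_{\eta^n}(w)$ increase with $n$, so we may choose $k\ge1$ such that
\[
\sum_{|w|=d_0}\big(p_{\eta^n}(w)-p_{\eta^k}(w)\big)\le\frac{\delta^2}{8B^2}\qquad\text{for all }n\ge k .
\]
Choose an integer $L\ge d_0$ with $2kd_0/L\le\delta^2/(2B^2)$, and put $d=2L$. Now fix $n\ge k$ and write $\eta=\eta^n$. Call $r=(t_1,\dots,t_n)$ \emph{good} if every cylinder of depth $d_0$ which is occupied by $r$ is already occupied by $(t_1,\dots,t_k)$. By Lemma \ref{compose} and the choice of $k$, the sum of $\|\eta_r\|_2^2$ over the tuples which are not good is at most $\delta^2/(8B^2)$.

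Next we construct a framed $F$-set. For $g\in F$ and $t\in\Cant$, let $j(g,t)=|w'|-|w|$, where $w$ is a long prefix of $t$ and $g\iota_w=\iota_{w'}$. This is a cocycle. Let $S$ be the set of triples $s=(r,\ell,\Theta)$ in which $r\in D^n$, $\ell\in\mathbb Z^k$, and $\Theta$ is a finite subset of $E$ whose members have disjoint images. The group $F$ acts on $S$ by
\[
g(r,\ell,\Theta)=\big(gr,\ \ell+(j(g,t_i))_{i\le k},\ g\Theta\big).
\]
Let $K_s$ be the complement of the union of the images of the members of $\Theta$. An element which fixes $s$ preserves the order, so it fixes each member of $\Theta$ and is the identity outside $K_s$. Thus $S$ is framed.

Suppose that $\ell$ has positive coordinates. Call a word \emph{internal} if it is a prefix of some $t_i$, with $i\le k$, and has length less than $\ell_i$. Call a word a \emph{leaf} if it is not internal but is obtained from an internal word by adding one digit. The cylinders of the leaves partition $\Cant$. Let $\Theta(r,\ell)$ be the set of those $\iota_v$ for which $v$ is a leaf and $r$ occupies $[v]$, and put $s(r,\ell)=(r,\ell,\Theta(r,\ell))$. If no $\ell_i$ exceeds $d$, then $K_{s(r,\ell)}$ is a union of cylinders of depth $d$ and is contained in $U_r$.

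We claim that if $g\in A$, if $r$ is good, and if every $\ell_i$ exceeds $d_0$, then
\begin{equation}\label{equivariant}
g\,s(r,\ell)=s(gr,\ell'),\qquad\text{where }\ell'=\ell+(j(g,t_i))_{i\le k}.
\end{equation}
Let $|w|=d_0$ and $g\iota_w=\iota_{w'}$, and suppose that $r$ occupies $[w]$. Then $[w]$ contains some $t_i$ with $i\le k$. So $w$ is internal for $(r,\ell)$, and $w'$ is internal for $(gr,\ell')$. It follows that every occupied leaf for $(r,\ell)$ properly extends such a $w$, and every occupied leaf for $(gr,\ell')$ properly extends such a $w'$. Furthermore $wx$ is internal for $(r,\ell)$ exactly when $w'x$ is internal for $(gr,\ell')$, and $r$ occupies $[wx]$ exactly when $gr$ occupies $[w'x]$. This proves (\ref{equivariant}).

Define an isometry $W:\ell^2(D^n)\to\ell^2(S)$ by
\[
W\delta_r=L^{-k/2}\sum_{\ell\in(L,2L]^k}\delta_{s(r,\ell)},
\]
and let $\eta'=(W\otimes1)\eta$. This is an $S$-column which satisfies hypothesis (2) of Proposition \ref{inside}. For $g\in A$, the vectors $\sigma(g)W\delta_r-W\delta_{gr}$ are mutually orthogonal as $r$ varies. Each has squared norm at most $4$. When $r$ is good the squared norm is at most $2kd_0/L$, by (\ref{equivariant}). Hence $\|\Delta(g)\eta'-(W\otimes1)\Delta(g)\eta\|_2\le\delta/B$. Since $\eta$ is balanced and has defect at most $\delta$, we obtain
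\[
\|\Delta(\gamma^0)\eta'-\eta'\gamma\|_2\le\delta+\|\Delta(\gamma^0)\eta-\eta\gamma\|_2\le3\delta\qquad(\gamma\in\Sigma).
\]

The column $\eta'$ need not be balanced, so we cannot simply replace $\gamma^0$ by $\gamma$. We use a polar decomposition instead. Let $v\in L^2(\Acal_S)$ be a truncation of $\eta'$ to finitely many coordinates, with $\|v-\eta'\|_2\le\delta$. Its left support is a finite projection, so $v=u|v|$ for some unitary $u\in\Acal_S$. Suppressing $\Delta$ from the notation, we have $\|\gamma^0v-v\gamma\|_2\le5\delta$. Therefore
\[
\big\|\gamma^*|v|^2\gamma-|\gamma^0v|^2\big\|_1\le10\delta .
\]
Also $|v|^2-|\gamma^0v|^2$ is positive, and its trace is $\|v\gamma\|_2^2-\|\gamma^0v\|_2^2\le10\delta$. The Powers--St\o rmer inequality now gives $\|\gamma|v|-|v|\gamma\|_2\le\sqrt{20\delta}$. Define $\pi(x)=u\Delta(x)u^*$. Then
\[
\|\pi(\gamma)\eta'-\eta'\gamma\|_2\le2\delta+\sqrt{20\delta}\le7\sqrt\delta=\delta_0\qquad(\gamma\in\Sigma),
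\]
which is hypothesis (1). Let $\mu$ be the observable provided by Proposition \ref{inside}. Since $K_{s(r,\ell)}\subseteq U_r$,
\[
\sum_r\ip{\mu(U_r)\eta_r,\eta_r}\ge\sum_s\ip{\mu(K_s)\eta'_s,\eta'_s}\ge c(d).\qedhere
\]
\end{proof}

We can now reach the contradiction. Let $d$ and $k$ be as in Lemma \ref{frames} and let $n\ge k$. By that lemma, Lemma \ref{discrete} and dominated convergence, there is a balanced $D$-column $\theta$ of defect at most $2^{-n-1}\delta$ such that
\[
\sum_{|w|=d}\big(p_{\eta^n*\theta}(w)-p_{\eta^n}(w)\big)=\sum_r\ip{\mu_\theta(U_r)\eta^n_r,\eta^n_r}\ge\frac{c(d)}2 .
\]
Thus $G_n\ge4^{-d}c(d)/2$ for every $n\ge k$, which is incompatible with (\ref{gains}).

\begin{proof}[Proof of Theorems \ref{main}, \ref{disjoint} and \ref{alternative}]
Suppose that a nonamenable subalgebra $N_0$ of $M$ has the product gap. Let $z$ and $u_1,\dots,u_n$ be as in Theorem \ref{minnorm}. By Theorem \ref{mcduff} we may replace $M$ by $zMz$, so that the $u_i$ are unitaries of $M$. Let $m$ be the law of $u_i^*u_j$ for independent uniformly distributed $i$ and $j$. Let $\Lambda$ be the group generated by its support, and let $N$ be the von Neumann algebra generated by $\Lambda$. Then $m$ is symmetric, $N$ inherits the product gap from $N_0$, and
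\[
\rho=\Big\|\frac1n\sum_iu_i\otimes\overline{u_i}\Big\|^2<1 .
\]
These are the assumptions which we have just shown to be contradictory. This proves Theorem \ref{alternative}. Theorem \ref{disjoint} follows by Proposition \ref{crossed}. Theorem \ref{main} is the case $P=\mathbb C$, since $L(\Ftwo)$ is not amenable.
\end{proof}

\end{document}
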